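\documentclass[10pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{expl}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\bC}{\mathbb C}
\newcommand{\bK}{\mathbb K}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fU}{\mathfrak U}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\End}{End}
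\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\df}{def}

\title{Betti ranks on products and unlikely intersections in abelian schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\xi$ be a generating section of an abelian scheme over a variety of dimension $d$ defined over $\Qb$. Pink's conjecture predicts that the points where $\xi$ falls into a flat subgroup of codimension greater than $d$ are not Zariski dense. We prove this for every $d$, provided that each non-isotrivial simple factor occurs once or has maximal variation. The isotrivial part is arbitrary, and there is no assumption of non-degeneracy or of bounded height. For every abelian scheme, we prove the conjecture for subgroups whose identity component lies in the isotrivial part. This is a common generalization of relative Manin--Mumford over $\Qb$ and of the Zilber--Pink theorem for abelian varieties. As an application, we confine the finite orbits on a double family of simple abelian varieties of maximal variation, uniformly in one of the translations.
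\end{abstract}

\makeatletter
\@starttoc{toc}
\makeatother

\section{Introduction}

A section $\xi$ of an abelian scheme $\cG/S$ acts on the total space by fibrewise translation. The orbits over a point $s$ are governed by the smallest algebraic subgroup containing $\xi(s)$. Suppose that $\xi$ is \emph{generating}, that is, $\bZ\xi$ is Zariski dense in $\cG$. Pink \cite[Conjecture~6.1]{Pink} conjectured that this subgroup has codimension at most $\dim S$ for all $s$ in a dense open subset of $S$.

Two extreme cases are known in every dimension. For finite subgroups, the statement is the relative Manin--Mumford theorem of Gao and Habegger \cite{GH}. Dolce and Tropeano \cite{DT} use it to confine finite orbits on varieties with two abelian fibrations, extending work of Corvaja, Tsimerman and Zannier \cite{CTZ}. For constant $\cG$, the statement is the abelian Zilber--Pink conjecture, proved in a recent manuscript of OpenAI \cite{OAI}.

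We study the case in which the family varies and the subgroups have positive dimension. Here the known results concern subgroups coming from the generic fibre. Barroero and Capuano \cite{BC} treat curves. Barroero, Capuano, Ge and Tropeano \cite{BCGT} treat higher dimensions away from the degeneracy locus, where Ge's theorem \cite{Ge} bounds the height.

The main difficulty is that the degeneracy locus can be all of $S$. The coordinates of an unlikely point may then have heights of very different sizes, tied together by a relation with very large coefficients. We handle this by a rank inequality which treats all the height scales at once, in the constant and the varying factors together.

\subsection{Main results on unlikely intersections}

Let $S$ be a variety of dimension $d$ over $\Qb$, and let $\xi$ be a generating section of an abelian scheme $\cG/S$. An algebraic subgroup of $\cG_s$ is \emph{flat} if its identity component is a specialization of an abelian subvariety of the geometric generic fibre. Put
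\[
\fU(\xi):=\{s\in S(\Qb):\ \xi(s)\text{ lies in a flat subgroup of }\cG_s\text{ of codimension}>d\}.
\]
A subvariety $X\subseteq\cG$ dominating $S$ is covered by taking $X$ as the base and using the tautological section.

After shrinking $S$, passing to a finite cover and applying an isogeny, we can write
\begin{equation}\label{eq:decomp}
\cG=A\times B_1^{r_1}\times\dots\times B_t^{r_t},\qquad \xi=(y,\sigma_1,\dots,\sigma_t).
\end{equation}
Here $A$ is constant, and the $B_i$ are geometrically simple, non-isotrivial and pairwise non-isogenous. We call $\sigma_i$ \emph{modular} if the pair $(B_i^{r_i},\sigma_i)$ is defined over an algebraic extension of the field of moduli of $B_i$. This is automatic if $B_i$ has maximal variation, or if the pair is pulled back from a base on which $B_i$ has maximal variation, for instance from a curve.

\begin{mainthm}\label{thm:A}
Assume that, for each $i$, either $r_i=1$ or $\sigma_i$ is modular. Then $\fU(\xi)$ is not Zariski dense in $S$.
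\end{mainthm}

The hypothesis always holds when $d=1$. In every dimension it holds for fibre products of one-parameter families, with sections defined over their own parameter curves, and one may add any constant factor. The second theorem makes no assumption on $\cG$.

\begin{mainthm}\label{thm:B}
Consider the points $s\in S(\Qb)$ such that $\xi(s)$ lies in an algebraic subgroup of $\cG_s$ of codimension $>d$ whose identity component is contained in the isotrivial part of $\cG$. These points are not Zariski dense in $S$.
\end{mainthm}

For finite subgroups this is relative Manin--Mumford over $\Qb$. For constant $\cG$ it is the non-density form of the abelian Zilber--Pink theorem. The following example belongs to neither case.

\begin{expl}
Let $S$ be a threefold with a nonconstant function $\lambda$. Let $y_1,y_2$ be maps from $S$ to an abelian threefold $A$, with $(y_1,y_2)$ generating. Consider the two conditions
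\[
\bigl(2,\sqrt{4-2\lambda(s)}\bigr)\text{ is torsion on }Y^2=X(X-1)(X-\lambda(s)),
\qquad y_2(s)\in\bZ\,y_1(s).
\]
They have codimensions $1$ and $3$, so neither is unlikely. By Theorem~\ref{thm:B}, the points satisfying both are not Zariski dense. This includes the degenerate case in which $y_1(S)$ is a curve or a surface.
\end{expl}

The third theorem shows that, in the remaining cases, only points of large height in the fibres can violate the conjecture. We write $\hat h$ for a fibrewise N\'eron--Tate height and $h_F$ for the stable Faltings height.

\begin{mainthm}\label{thm:C}
Let $\cG$ be arbitrary and let $C>0$. The points $s\in\fU(\xi)$ such that
\[
\hat h(y(s))\le C,\qquad \hat h(\sigma_i(s))\le C\max\{1,h_F(B_{i,s})\}\quad(1\le i\le t)
\]
are not Zariski dense in $S$.
\end{mainthm}

We do not prove the conjecture in full. Our results leave open the points of larger height in a repeated factor whose section is not modular. They also do not cover subgroups which exist only in special fibres.

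We finally return to translations. Let $f_i\colon\cA'\dashrightarrow S_i'$, $i=1,2$, be a double family of abelian varieties in the sense of \cite{DT}, defined over $\Qb$. Thus each $f_i$ restricts, on a dense open subset $\cA_i\subseteq\cA'$, to a torsor under an abelian scheme $\cB_i/S_i$. Write $t_\tau$ for the translation by a section $\tau$. Let $R_i\subseteq S_i(\Qb)$ be the set of points at which some non-torsion section of $\cB_i$ takes a torsion value.

\begin{mainthm}\label{thm:D}
Assume that $(f_1,f_2)$ is dominant, and that $\cB_1,\cB_2$ are geometrically simple, non-isotrivial and of maximal variation. Let $t_2$ be the translation by a non-torsion section of $\cB_2$. There is a proper closed subset $Y\subsetneq\cA'$ containing every algebraic point $p$ with
\[
f_1(p)\in R_1,\qquad f_2(p)\in R_2,\qquad f_1(t_2(p))\in R_1 .
\]
In particular, one proper closed subset contains the algebraic points with finite orbit under $\langle t_\tau,t_2\rangle$, for all non-torsion $\tau\in\cB_1(S_1)$ simultaneously.
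\end{mainthm}

In \cite{DT} the closed subset depends on both translations. As explained there, it cannot in general be independent of both.

\subsection{A rank inequality across height scales}

Take a generic sequence in $\fU(\xi)$. Sorting the functions on $S$ by the growth of their heights splits $\cG$ into finitely many \emph{levels}, and divides the $d$ parameters of $S$ among them. After each level is rescaled, the relations satisfied by $\xi$ converge to a real endomorphism $\Psi$ of rank $>d$. Theorem~\ref{thm:rank} bounds the rank of such an endomorphism by the number of parameters, which gives a contradiction.

The proof takes place on a product of varieties, one for each level. Proposition~\ref{prop:rank} computes the rank of the Betti form of $\Psi$ on this product. It implies that the form is generically positive for a minimal counterexample. If all levels have unbounded height, the product theorem rules this out. If one level has bounded height, we obtain instead an equidistribution statement, and hence identities between Betti measures. We refute these by a difference map when that level has a free direction, and by monodromy (Proposition~\ref{prop:rigid}) when it has none.

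\subsection{Comparison with earlier work}

The plan of the proof of Theorem~\ref{thm:rank} comes from \cite{OAI}, where the abelian variety is constant. We take from it the decomposition into scales, the passage to quotients of a minimal counterexample, the generic rescaling of factors, the use of varieties defined over fields of bounded degree, and the comparison of measures on the bounded level. These ideas rest on the methods of Vojta and Faltings \cite{Voj,Fal} and of Ullmo and Zhang \cite{Ull,Zh}. We give all the arguments here, and do not assume the results of \cite{OAI} or \cite{GH}.

The new point is the presence of varying factors at every level. Proposition~\ref{prop:rank} extends Gao's rank formula \cite{Gao3} to real endomorphisms on products; real homomorphisms of abelian schemes were studied by Ge \cite{Ge}. In Proposition~\ref{prop:rigid}, the idea of separating holomorphic from antiholomorphic variables and then applying monodromy is used by K\"uhne \cite{Ku} for products of elliptic schemes. Proposition~\ref{prop:count} follows the counting method of Habegger and Pila \cite{HP}, as adapted to families in \cite{BC,GH}. We include its proof because we need it for degenerate sections.

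According to \cite{Semi}, Alp\"oge has announced a proof of the Zilber--Pink conjecture for all mixed Shimura varieties, without publishing it. We make no use of that announcement.

\paragraph{Organization of the paper.}
Section~\ref{sec:not} fixes notation. Section~\ref{sec:betti} contains the two geometric results, and Section~\ref{sec:heights} the height inequalities. Section~\ref{sec:main} proves the rank inequality, treats points of bounded height, and deduces Theorems~\ref{thm:A}--\ref{thm:D}.

\section{Notation and conventions}\label{sec:not}

\begin{itemize}
\item[$(1)$] Varieties are irreducible, and heights are absolute and logarithmic. We fix $\Qb\subset\bC$. An \emph{abelian subvariety} of an abelian scheme $\cG/Z$ is one of its geometric generic fibre. We shrink bases and pass to finite covers without comment, so that all endomorphisms and abelian subvarieties are defined over the base.

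Given a section $\xi$ and an abelian subvariety $G$, let $q_G$ be the classifying map of the pair $(\cG/G,\ \xi\bmod G)$, with values in a moduli space of polarized abelian varieties with a marked point. Put
\[
f(G):=\text{the dimension of the generic fibre of }q_G .
\]
The pair is defined over a finite extension of the function field of $q_G(Z)$.

\item[$(2)$] A \emph{real endomorphism} is an element $\Psi\in\End(\cG)\otimes\bR$. It acts on $\Lie\cG$. We write $\rk\Psi$ for its complex rank and $\rk(\Psi|G)$ for its rank on $\Lie G$. Fix a symmetric relatively ample bundle $\Theta$, of product type on products. Then $\Psi$ acts on each space $\cG_s(\Qb)\otimes\bR$, normed by $\|\cdot\|=\hat h^{1/2}$. Its operator norm is $O(|\Psi|)$, uniformly in $s$. The orthogonal projector onto the image of a real homomorphism $u$ is a polynomial in $uu^*$, so it is a real endomorphism.

\item[$(3)$] Over $\bC$, choose locally a period matrix $\Omega$ and a logarithm $z=\Omega\beta$ of $\xi$, with $\beta$ real. The \emph{Betti differential}
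\[
d\xi:=\Omega\,d\beta=dz-d\Omega\cdot\beta\colon TZ\longrightarrow\Lie\cG
\]
is complex linear at each point and does not depend on the choices. We write $|\Psi d\xi|^2$ for the semipositive $(1,1)$-form obtained by pulling back the polarization by $\Psi\circ d\xi$.

We use adelic line bundles as in Yuan--Zhang \cite{YZ}, and write them additively. A real number $\eta$ also denotes the trivial bundle with constant height $\eta$. The invariant extension $\ov\Theta$ is nef \cite[Theorem~6.1.1]{YZ}. By bilinearity we obtain a nef real adelic bundle $(\Psi\xi)^*\ov\Theta$, with height $\|\Psi\xi\|^2$ and curvature $|\Psi d\xi|^2$. Geometric intersection numbers of nef adelic bundles are integrals of their curvature forms \cite[\S5.4]{YZ}, \cite{Guo}. For nef bundles in dimension $e$, Yuan's inequality \cite[Theorem~5.2.2]{YZ} states that
\begin{equation}\label{eq:yuan}
\widehat{\operatorname{vol}}(\ov L-\ov L')\ge\ov L^{\,e+1}-(e+1)\,\ov L^{\,e}\cdot\ov L'.
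\end{equation}
If the volume of a bundle is positive, some multiple has a \emph{small section}: a nonzero section, defined over the ground number field, of norm at most $1$ at every place.

\item[$(4)$] Fix a non-principal ultrafilter on $\mathbb N$. Limits, the symbols $O$ and $o$, and assertions about the index $n$ refer to this ultrafilter. Let $\bK$ be the corresponding ultrapower of $\Qb$. We fix an isomorphism $\bK\simeq\bC$ over $\Qb$, so that varieties over $\bK$ are complex varieties.

A \emph{scale} is a sequence $H=(H_n)$ of real numbers $\ge1$ which either equals $1$ or tends to infinity. We write $H\ll H'$ if $H_n=o(H_n')$. Put
\[
\bK(H):=\{c\in\bK:h(c_n)=O(H_n)\},\qquad \bK^-(H):=\{c\in\bK:h(c_n)=o(H_n)\},
\]
except that $\bK^-(1):=\Qb$. Let $\bK_b$ consist of the elements of bounded degree over $\bQ$. All these sets are algebraically closed subfields. Northcott's theorem gives $\bK_b\cap\bK(1)=\Qb$.

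A subfield $K\subset\bK$ finitely generated over $\Qb$ is the function field of a smooth affine variety $X$. The inclusion is a point $x\in X(\bK)$, that is, a sequence $(x_n)$ avoiding each proper closed subset.

\item[$(5)$] For a point $P$ in the fibre over $s$ of a fixed abelian scheme, the Silverman--Tate estimate \cite{Sil} gives $\hat h(P)=O(1+h(P)+h(s))$ and $h(P)=O(1+\hat h(P)+h(s))$. Also $h_F\le O(1+h(s))$ on the fibres.
\end{itemize}

\section{Betti ranks on products and rigidity of Betti forms}\label{sec:betti}

This section is over $\bC$. We first show that the kernel of a Betti form on a product is accounted for by a product of abelian subvarieties. We then show that a Betti form of a varying family cannot satisfy a certain identity with constant forms.

\subsection{The rank formula}

Let $\xi$ be a section of an abelian scheme $\cG$ over a smooth variety $Z$, and let $\Psi$ be a real endomorphism. Let $\nu(\Psi)$ be the minimal dimension of $\ker(\Psi d\xi)$. It is attained on a dense open subset of $Z(\bC)$. Along the fibres of $q_G$, the map $d\xi$ takes values in $\Lie G$. Hence
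\begin{equation}\label{eq:easy}
f(G)\le\nu(\Psi)+\rk(\Psi|G).
\end{equation}
Let $U$ be the tangent space to the fibre of $q_G$ at a general point. Equality holds in \eqref{eq:easy} if and only if
\begin{equation}\label{eq:equality}
\ker(\Psi d\xi)\subseteq U\qquad\text{and}\qquad\Psi d\xi(U)=\Psi(\Lie G).
\end{equation}

Up to isogeny, $\xi$ is given by a map $q_0\colon Z\to\fA$ to a universal principally polarized abelian variety with level structure. Let $u\colon\bC^N\times\mathfrak H_N\to\fA$ be the uniformization, and let $V\rtimes\operatorname{GSp}(V)$ be the associated group. We use the following results of Gao; see \cite[Proposition~1.1]{Gao1} and \cite[Theorems~3.5 and~1.4]{Gao2}.

\begin{thm}[Gao]\label{thm:gao}\leavevmode
\begin{itemize}
\item[$(i)$] An irreducible bi-algebraic subset $W\subseteq\bC^N\times\mathfrak H_N$ is an orbit $\mathbf N(\bR)^+w$, where $w$ belongs to a connected mixed Shimura subdatum $(\mathbf Q,\mathcal Y)$ and $\mathbf N$ is normal in $\mathbf Q$. Its fibres over $\mathfrak H_N$ are affine spaces parallel to $\Lie G_W$, where $G_W$ is the abelian subscheme with homology $V\cap\mathbf N$. Over a finite cover of its base, $u(W)$ is the translate of $G_W$ by a torsion section and a constant section of the isotrivial part.
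\item[$(ii)$] If $\Lambda$ is an irreducible analytic subset and $W$ is its bi-algebraic closure, then
$\dim\Lambda^{\rm Zar}+\dim u(\Lambda)^{\rm Zar}\ge\dim\Lambda+\dim W$.
\item[$(iii)$] Fix a subvariety $Y\subseteq\fA$. The \emph{weak defect} of a subvariety $F\subseteq Y$ is its codimension in its bi-algebraic closure. Call $F$ \emph{weakly optimal} if every larger subvariety of $Y$ has larger weak defect. The bi-algebraic closures of the weakly optimal subvarieties come from finitely many triples $(\mathbf Q,\mathcal Y,\mathbf N)$.
\end{itemize}
\end{thm}

\begin{lem}\label{lem:AS}
Suppose that $q_0$ is quasi-finite. Let $\Lambda\subseteq Z$ be a germ of a complex submanifold on which $\Psi z=\Omega b$, where $b$ takes values in an algebraic subset of $\bC^{2N}$ of dimension at most $c$. Let $F$ be the Zariski closure of $\Lambda$, and let $W$ be the bi-algebraic closure of a lift of $\Lambda$. Then
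\[
\dim F\ge\dim\Lambda-c+\rk(\Psi|G_W).
\]
\end{lem}

\begin{proof}
The locus on which $\End(\cG)$ acts is bi-algebraic, so $\Psi$ acts over the image $W_0$ of $W$ in $\mathfrak H_N$. The condition on $\Lambda$ defines a constructible subset of $W$. Its fibres over $W_0$ have dimension at most $c+\dim(\Lie G_W\cap\ker\Psi)$. The Zariski closure of the lift therefore has dimension at most $\dim W+c-\rk(\Psi|G_W)$. Apply Theorem~\ref{thm:gao}$(ii)$.
\end{proof}

\begin{prop}\label{prop:rank}
Let $\xi_\ell$ be generating sections of finitely many abelian schemes $\cG_\ell/Z_\ell$. Put $Z=\prod Z_\ell$, $\cG=\prod\cG_\ell$ and $\xi=(\xi_\ell)$. For every real endomorphism $\Psi$ of $\cG$, there are abelian subvarieties $G_\ell\subseteq\cG_\ell$ such that $G=\prod G_\ell$ satisfies
\[
f(G)=\nu(\Psi)+\rk(\Psi|G).
\]
\end{prop}

\begin{proof}
We first find $G$ without requiring it to be a product. Replacing $Z$ by its image under $q_0$ lowers $\nu(\Psi)$ and every $f(G)$ by $f(0)$. For this step we may thus assume that $q_0$ is quasi-finite.

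Let $I$ be the isotrivial part of $\cG$. Non-isotrivial factors coming from different $Z_\ell$ are not isogenous, so $\xi$ generates $\cG/I$. Choose a point $p$ at which the kernel has dimension $\nu(\Psi)$, and which is very general in the following sense: $\xi(p)$ generates $(\cG/I)_p$, the fibre $\cG_p$ has no extra endomorphisms, and each $q_G$ has its generic fibre dimension at $p$.

The level set $\Lambda$ of $\Psi\beta$ near $p$ is a complex manifold of dimension $\nu(\Psi)$. Lemma~\ref{lem:AS} with $c=0$ gives $\dim F\ge\nu(\Psi)+\rk(\Psi|G_W)$. By the choice of $p$, the subscheme $G_W$ agrees over $F$ with an abelian subvariety $G$ of $\cG$. By Theorem~\ref{thm:gao}$(i)$, the section $\xi|_F$ is torsion in every quotient of $(\cG/G)|_F$ without isotrivial factor. Such a quotient is also a quotient of $(\cG/I)|_F$, so it is zero by the choice of $p$. Thus $(\cG/G)|_F$ is isotrivial and the image of $\xi$ in it is constant. So $q_G$ contracts $F$, and $f(G)\ge\dim F$. With \eqref{eq:easy}, this gives equality.

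We now return to the product. For positive real numbers $t=(t_\ell)$, put $\Psi_t:=\Psi\circ\operatorname{diag}(t_\ell)$. Since $TZ=\bigoplus TZ_\ell$, we have
\[
\ker(\Psi d\xi)=\operatorname{diag}(t_\ell)\ker(\Psi_td\xi).
\]
There are only countably many abelian subvarieties. Hence a single $G'$ satisfies \eqref{eq:equality} for $\Psi_t$, for all $t$ in a countable Zariski dense set $T$. Let $G_\ell$ be the projection of $G'$ to $\cG_\ell$, and put $G=\prod G_\ell\supseteq G'$.

Choose a point which is general for all $t\in T$. Let $U'\subseteq U$ be the tangent spaces there to the fibres of $q_{G'}$ and $q_G$. The space $U$ is stable under diagonal scalings, so it contains $\ker(\Psi d\xi)$. Let $\lambda$ be a linear form vanishing on $\Psi d\xi(U)$. For $t\in T$, it vanishes on $\Psi_td\xi(U')=\Psi_t(\Lie G')$. This condition is linear in $t$, so it holds for all $t$. Therefore $\lambda$ vanishes on each $\Psi(\Lie G_\ell)$. Thus $G$ satisfies \eqref{eq:equality}.
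\end{proof}

\subsection{Rigidity of Betti forms}

\begin{prop}\label{prop:rigid}
Let $X$ be a smooth variety of dimension $g\ge1$, and let $\sigma$ be a generating section of an abelian scheme $B/X$ without isotrivial factor. Let $\Psi$ be a real endomorphism of rank $g$ such that $\omega:=|\Psi d\sigma|^2$ is positive at some point. Let $\alpha_1,\dots,\alpha_r$ be regular $1$-forms on $X$. If
\[
\omega^{g-1}\wedge i\sum_k\alpha_k\wedge\ov\alpha_k=c\,\omega^g
\]
for a constant $c$, then all the $\alpha_k$ are zero.
\end{prop}

\begin{proof}
Shrink $X$ so that $TX$ and $\Psi(\Lie B)$ are trivial. Work on a small ball where $\omega>0$. Let $\Omega$ be the $g\times2g$ period matrix of the real local system $\Psi H_1(B,\bR)$, and write $z=\Psi\log\sigma=\Omega\beta$. The matrix $v=dz-d\Omega\cdot\beta$ is invertible. Define row vectors
\[
a_k:=\alpha_kv^{-1},\qquad p_k:=a_k\Omega .
\]
The polarization gives a constant Hermitian form $Q$ on $\bC^{2g}$, positive definite on the row space of $\Omega$. The hypothesis says that $\sum_kQ(p_k)$ is constant.

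After clearing denominators, this is a polynomial identity in $\Omega,z,d\Omega,dz,\alpha_k$ and their complex conjugates. It remains true when the conjugates are evaluated at an independent point. We may then continue analytically in each of the two points separately. So we may apply to $(\Omega,z)$ any element of the Zariski closure of its monodromy group, and likewise to the conjugates. By Andr\'e's theorem \cite[Theorem~3]{And}, for a generating section of a family without isotrivial factor this closure contains every translation $z\mapsto z+\Omega w$ with $w\in\bC^{2g}$. The identity therefore holds with $z+\Omega w$ in place of $z$.

Fix a point $x$ and take $w\in\ker\Omega(x)$. This leaves $z(x)$ and $\beta(x)$ unchanged, and replaces $v$ by $v+d\Omega\cdot w$ at $x$. The holomorphic map
\[
w\longmapsto\bigl(\alpha_k(v+d\Omega\cdot w)^{-1}\bigr)_k
\]
thus has constant norm near $0$, so it is constant. It follows that
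\begin{equation}\label{eq:higgs}
a_k\,d\Omega\cdot w=0\qquad\text{for all }w\in\ker\Omega .
\end{equation}

Near $x$, choose a holomorphic vector $b$ with $z=\Omega b$ and $b(x)=\beta(x)$. Then $\beta-b\in\ker\Omega$, so \eqref{eq:higgs} gives $\alpha_k=a_k(dz-d\Omega\cdot b)$. Hence $a_k$ and $p_k$ are holomorphic. By \eqref{eq:higgs} again, $dp_k$ vanishes on $\ker\Omega$, so it takes values in the row space of $\Omega$. Applying $\partial\ov\partial$ to the constant $\sum Q(p_k)$ gives $\sum Q(dp_k)=0$. Thus each $p_k$ is constant.

The identity $\alpha_k=p_k\,d\beta$ persists under analytic continuation, and $d\beta$ has rank $2g$. Therefore $p_k$ is invariant under monodromy. Since $B$ has no isotrivial factor, the theorem of the fixed part gives $p_k=0$.
\end{proof}

\section{Height inequalities on products}\label{sec:heights}

\subsection{Systems}

\begin{defn}\label{def:system}
A \emph{system} has finitely many \emph{levels} $\ell$, with scales $H_\ell$ totally ordered by $\ll$. If the scale $1$ occurs, it has index $0$ and is called the \emph{bounded level}. Each level carries
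\begin{itemize}
\item a subfield $K_\ell=\Qb(X_\ell)\subset\bK(H_\ell)$, with associated point $x_\ell\in X_\ell(\bK)$;
\item an abelian scheme $\cG_\ell=\cB_\ell\times A_\ell$ over $X_\ell$, where $A_\ell$ is constant and $\cB_\ell$ has no isotrivial factor;
\item a generating section $\xi_\ell=(\varsigma_\ell,y_\ell)$.
\end{itemize}
The system also has a real endomorphism $\Psi=\Phi\times\prod\Psi_\ell$ of $\cG=\prod\cG_\ell$. Here $\Phi$ acts on $A=\prod A_\ell$ and $\Psi_\ell$ acts on $\cB_\ell$. We require:
\begin{enumerate}
\item[(S1)] $\lim\bigl\|\Psi\bigl((H_{\ell,n}^{-1/2}\,\xi_\ell(x_{\ell,n}))_\ell\bigr)\bigr\|=0$.
\item[(S2)] If $H_\ell\ne1$, no nonzero quotient of the pair $(\cG_\ell,\xi_\ell)$ at $x_\ell$ is defined over $\bK^-(H_\ell)$.
\item[(S3)] If there is a bounded level, $\Psi_0\,d\varsigma_0$ has generic rank $\rk\Psi_0$.
\end{enumerate}
Let $m_\ell$ be the transcendence degree of $K_\ell\,\bK^-(H_\ell)$ over $\bK^-(H_\ell)$, and put $m:=\sum m_\ell$.
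\end{defn}

\begin{thm}\label{thm:rank}
Every system satisfies $\rk\Psi\le m$.
\end{thm}

The proof is given in Subsection~\ref{sub:rank}. We first attach a product variety and a line bundle to a system.

Enlarge $K_\ell$ so that it contains a finitely generated field $K_\ell^-\subseteq\bK^-(H_\ell)$ with $\trdeg(K_\ell/K_\ell^-)=m_\ell$. For $\ell\ne0$, generators of $K_\ell^-$ define a map $\pi_\ell$ from $X_\ell$ to a projective space. Put
\[
\Bbbk_\ell:=\begin{cases}\bK^-(H_\ell)&\text{if there is no bounded level},\\
\bK_b\cap\bK(H_\ell)&\text{if there is a bounded level}.\end{cases}
\]
Let $Z_\ell$ be the smallest subvariety of $X_\ell$ defined over $\Bbbk_\ell$ and containing $x_\ell$. Define $Z_\ell'\subseteq Z_\ell$ in the same way over the algebraic closure of $\Bbbk_\ell K_\ell^-$. Then $Z_0=Z_0'=X_0$. For $\ell\ne0$, the variety $Z_\ell'$ is a component of a generic fibre of $\pi_\ell|_{Z_\ell}$. Put
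\[
Z=\prod Z_\ell,\qquad Z'=\prod Z_\ell',\qquad e_\ell=\dim Z_\ell,\qquad e=\sum e_\ell .
\]
For a system, \emph{the numbers $\nu(\Psi)$ and $f(G)$ are always computed on $Z'$}. Each $Z'_\ell$ dominates $X_\ell$ as a scheme. So $\xi_\ell$ is still generating on $Z_\ell'$, and $\cG_\ell$ acquires no new abelian subvarieties there. The form
\[
\omega:=|\Psi d\xi|^2+\sum_{\ell\ne0}\pi_\ell^*\omega_{FS}
\]
has a kernel of dimension at most $\nu(\Psi)$ at a general point of $Z$.

The variety $Z$ is represented by subvarieties $Z_n=\prod Z_{\ell,n}$ over $\Qb$, of bounded degree, containing $x_n=(x_{\ell,n})$. They are fibres of one family, and $Z$ is a geometric generic fibre of that family. If there is a bounded level, they are defined over number fields of bounded degree. Let $h(Z_{\ell,n})$ be the height of the Chow form.

Choose positive rational numbers $a_\ell=a_{\ell,n}\sim H_{\ell,n}^{-1/2}$, with $a_0=1$, and put
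\[
\Pi:=\prod a_\ell^{2e_\ell},\qquad\theta:=\sum a_\ell^2\bigl(1+h(Z_{\ell,n})\bigr).
\]
We usually omit the index $n$ from such quantities. Choose rational numbers $\eta\sim\theta^{1/2}$. Both $\theta$ and $\eta$ are $O(1)$, and they are $o(1)$ if there is no bounded level. On $\prod X_\ell$, consider the nef bundle
\[
\ov L:=\bigl(\Psi\operatorname{diag}(a_\ell)\,\xi\bigr)^*\ov\Theta+\sum_{\ell\ne0}a_\ell^2\,\pi_\ell^*\ov{\mathcal O}(1).
\]
By (S1), $\lim h_{\ov L}(x_n)=0$.

Write $\ov D\le\ov D'$ if the difference is the sum of a nef bundle and an effective adelic divisor supported outside $\prod X_\ell$. Heights, and intersection numbers of nef bundles on $Z_n$, are monotone for this order. Choose sufficiently ample nef Hermitian bundles $\ov N_\ell$ on projective models of the $X_\ell$, dominating a boundary divisor. With $\ov N:=\sum a_\ell^2\ov N_\ell$, we then have
\begin{equation}\label{eq:sizes}
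\ov L\le\ov N,\qquad h_{\ov N}(x_n)=O(1),\qquad N^e\cdot Z_n=O(\Pi),\qquad\ov N^{\,e+1}\cdot Z_n=O(\theta\Pi).
\end{equation}
The last two estimates follow by expanding on the product $Z_n$.

For $\delta>0$, we approximate $\ov L$ in two steps. First replace $\Phi$ and the $\Psi_\ell$ by nearby rational endomorphisms. Then replace each $(\Psi_\ell\varsigma_\ell)^*\ov\Theta$ by a nef Hermitian bundle on a model, close to it in the boundary topology. These choices do not depend on $n$. They give a nef bundle $\ov L_\delta$ on a fixed product of projective compactifications, with
\begin{equation}\label{eq:approx}
\pm(\ov L-\ov L_\delta)\le\delta\ov N .
\end{equation}
The bundle $\ov L_\delta$ is a combination of finitely many fixed bundles, with coefficients $a_\ell a_{\ell'}$. Their metrics are continuous, and come from a model at almost all places. By \eqref{eq:sizes}, passing from $\ov L$ to $\ov L_\delta$ changes the intersection numbers used below by $O(\delta\Pi)$.

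The curvature of $\ov L$ is obtained from $\omega$ by scaling $TZ_{\ell,n}$ by $a_\ell$. Therefore
\begin{equation}\label{eq:degree}
c_1(\ov L)^e=\Pi\,\omega^e\ \text{ on }Z_n,\qquad\lim\frac{L^e\cdot Z_n}{\Pi}=\lim\int_{Z_n}\omega^e=\int_Z\omega^e .
\end{equation}
For the last equality, take all $a_\ell=1$. The intersection numbers of $L_\delta$ on $Z_n$ and on $Z$ then agree, and we let $\delta\to0$. The same argument applies to mixed products of the summands of $\omega$. If $\nu(\Psi)=0$, the limit in \eqref{eq:degree} is positive.

\subsection{Small sections and the product theorem}

Let $P\ne0$ be a multihomogeneous polynomial on $\prod\bP^{e_\ell}$, of multidegree $(d_\ell)$, over a number field $k'$. Its \emph{index} at a point $p$ is the least value of $\sum|\tau_\ell|/d_\ell$ over the multi-indices $\tau$ with $\partial^\tau P(p)\ne0$. We use Faltings' product theorem in the form given by Evertse \cite{Ev}.

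\begin{thm}\label{thm:product}
Given $(e_\ell)$ and $\varepsilon>0$, there is a constant $c$ with the following property. Suppose that $d_\ell\ge c\,d_{\ell+1}$ for all $\ell$, and that $P$ has index at least $\varepsilon$ at $p$. Then some $p_\ell$ lies on a proper subvariety of $\bP^{e_\ell}$ of degree at most $c$. This subvariety is defined over an extension of $k'$ of degree at most $c$, and has height at most $c\,(h(P)+\sum d_j)/d_\ell$.
\end{thm}

The case of one factor reduces to that of two, by adding a factor $\bP^1$ whose marked point has large degree over $k'$.

\begin{lem}\label{lem:transfer}
Assume $e\ge1$. Fix projective compactifications $\ov X_\ell$ and very ample bundles $\ov M_\ell$ on them, with nef adelic metrics. Put $\ov M=\sum a_\ell^2\ov M_\ell$. Let $\ov D=\ov D_n$ be a rational combination, with bounded coefficients, of finitely many fixed adelic bundles on $\prod\ov X_\ell$. All metrics are assumed to come from a model at almost all places. Suppose that
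\begin{itemize}
\item[$(i)$] $\ov D$ has positive arithmetic volume on the closure $\ov Z_n$;
\item[$(ii)$] $\ov M+\eta-\ov D$ is nef, with ample underlying bundle.
\end{itemize}
Then $\lim h_{\ov D}(x_n)\ge0$.
\end{lem}

\begin{proof}
Suppose that the limit is less than $-2c_0<0$. By \eqref{eq:yuan}, the bundle $\ov M+2\eta-\ov D$ also has positive volume on $\ov Z_n$. For a suitable large integer $k=k(n)$, choose small sections $s$ of $k\ov D$ and $s'$ of $k(\ov M+2\eta-\ov D)$ on $\ov Z_n$, over its field of definition.

Embed $\ov X_\ell$ by $M_\ell$. Choose a linear projection with rational coefficients which induces a finite map $\rho_\ell\colon\ov Z_\ell\to\bP^{e_\ell}$. Since $x_\ell$ is generic in $Z_\ell$ over $\Bbbk_\ell$, the map $\rho_\ell$ is \'etale at $x_\ell$, and $\rho_\ell(x_\ell)$ is generic over $\Bbbk_\ell$. Affine coordinates centred at $\rho_\ell(x_{\ell,n})$ give local coordinates $u_\ell$ on $Z_{\ell,n}$.

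\smallskip\noindent\emph{The section $s$ has large index.}
Give the places $v$ their usual normalized weights. By uniform continuity of the fixed metrics, there are radii $\gamma_v\le1$ with the following properties. They are independent of $n$ and equal $1$ at almost all places. On every open ball of radius $\gamma_v$ for the projective distance, $k\ov D$ has an analytic frame whose logarithmic norm varies by at most $k\epsilon_v$, where $\sum_v\epsilon_v\le c_0$.

Near $x_{\ell,n}$, the variety $Z_{\ell,n}$ is cut out by equations of bounded degree with a nonzero Jacobian minor. The equations, the point and the minor have height $O(H_\ell)$. The implicit function theorem therefore gives radii $r_{\ell,v}\le1$ with
\[
\sum_v\log(1/r_{\ell,v})=O(H_\ell),
\]
such that the open polydisc $|u_\ell|_v<r_{\ell,v}$ parametrizes a neighbourhood of $x_{\ell,n}$ inside the ball of radius $\gamma_v$.

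Among the nonzero Taylor coefficients of $s$ at $x_n$, choose one whose multi-index $\tau$ minimizes $\sum|\tau_\ell|a_\ell^{-2}$. By minimality, this coefficient is a nonzero element of the fibre of $kD$ at $x_n$, independent of the frame. Cauchy's inequality and the product formula give
\[
k\,h_{\ov D}(x_n)\ge-kc_0-O\Bigl(\sum|\tau_\ell|H_\ell\Bigr).
\]
Hence $\sum|\tau_\ell|/(ka_\ell^2)\ge c_1$, with $c_1>0$ independent of $n$.

\smallskip\noindent\emph{Passage to a polynomial.}
The product $ss'$ is a section of $kM=\rho^*\mathcal O((ka_\ell^2)_\ell)$, where $\rho=\prod\rho_\ell$. Let $P$ be its norm under $\rho$. This is a nonzero polynomial of multidegree $d_\ell=ka_\ell^2\deg\rho$. The quotient $P/(ss')$ is regular at the smooth point $x_n$. So the index of $P$ at $\rho(x_n)$ is at least $c_1/\deg\rho$.

Apply the Nullstellensatz over the field of definition of $Z_\ell$. It shows that the metrics of $\ov M_\ell$ and $\rho_\ell^*\ov{\mathcal O}(1)$ on $\ov Z_{\ell,n}$ differ by factors whose logarithms have total size $O(1+h(Z_{\ell,n}))$. Bounding the coefficients of $P$ by its supremum norms, we obtain
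\[
h(P)+\sum d_\ell=O\bigl(k(\eta+\theta)\bigr).
\]

The ratios of successive $d_\ell$ tend to infinity, so Theorem~\ref{thm:product} applies to the factors with $e_\ell>0$. For some $\ell$, the point $\rho_\ell(x_{\ell,n})$ lies on a proper subvariety of bounded degree and of height $O((\eta+\theta)H_\ell)$. If there is no bounded level, this height is $o(H_\ell)$. If there is one, the height is $O(H_\ell)$ and the field of definition has bounded degree. In both cases we obtain a proper subvariety over $\Bbbk_\ell$ containing $\rho_\ell(x_\ell)$. This is a contradiction.
\end{proof}

\subsection{Two consequences}

\begin{prop}\label{prop:high}
If a system has no bounded level and $\nu(\Psi)=0$, then $m=0$.
\end{prop}

\begin{proof}
Here $m=e$. Suppose that $e\ge1$. Some $x_\ell$ is then not rational over $\bK^-(H_\ell)$, so $\lim h_{\ov N}(x_n)>0$. By \eqref{eq:sizes}--\eqref{eq:degree}, we can fix rational numbers $0<\delta<\varepsilon$ and $c>0$ such that
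\[
(L_\delta^e-e\varepsilon L_\delta^{e-1}N)\cdot Z_n\ge c\,\Pi .
\]
Put $\ov D=\ov L_\delta+\eta-\varepsilon\ov N$. By \eqref{eq:yuan}, its volume on $\ov Z_n$ is at least $(e+1)c\,\eta\Pi-O(\theta\Pi)$. This is positive, since $\theta=o(\eta)$. Condition $(ii)$ of Lemma~\ref{lem:transfer} holds for sufficiently large fixed $\ov M_\ell$. The lemma and \eqref{eq:approx} give
\[
0\le\lim h_{\ov D}(x_n)\le(\delta-\varepsilon)\lim h_{\ov N}(x_n)<0,
\]
which is absurd.
\end{proof}

Now suppose that there is a bounded level, that $m_0\ge1$, and that $\nu(\Psi)=0$. Fix a totally imaginary number field $k_0\subset\bC$ over which the fixed data are defined. Let $k_n\supseteq k_0$ be a field of definition of $Z_n$, of bounded degree. For each $k_0$-embedding $\tau\colon k_n\to\bC$, let $\mu_n^\tau$ be the image on $X_0(\bC)$ of the measure $\omega^e$ on $Z_n^\tau$, normalized to mass one.

Write $\omega=\omega_0+\omega'$, where $\omega_0:=|\Psi_0d\varsigma_0|^2$. The form $\omega'$ is pulled back from $A_0\times\prod_{\ell\ne0}X_\ell$, where it is invariant under translation by $A_0$. Integration over the unbounded levels therefore sends
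\begin{equation}\label{eq:push}
\omega_0^j\wedge\omega'^{\,e-j}\quad\text{to}\quad\omega_0^j\wedge y_0^*\kappa_j,
\end{equation}
where $\kappa_j$ is an invariant semipositive form on $A_0$ of bidegree $(m_0-j,m_0-j)$, depending on $n$ and $\tau$. This formula holds at every point of $X_0(\bC)$.

Thus the $\mu_n^\tau$ lie in a compact subset of a fixed finite-dimensional space of integrable real-analytic forms. Let $\mu(\Psi)$ be the limit of their averages over $\tau$. It is a probability measure, and the densities converge pointwise.

\begin{prop}\label{prop:equi}
The Galois orbits of the $x_{0,n}$ over $k_0$ equidistribute to $\mu(\Psi)$. In particular, $\mu(\Psi)$ is the same for all $\Psi$ with $\nu(\Psi)=0$ which make the given levels into a system.
\end{prop}

\begin{proof}
Let $\varphi$ be a smooth function on $X_0(\bC)$, constant outside a compact set, with $\int\varphi\,d\mu(\Psi)>0$. It suffices to prove that the averages of $\varphi$ over the orbits have nonnegative limit. Indeed, we may then add constants to $\varphi$ and change its sign.

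Let $\ov{\mathcal O}(\varphi)$ be the trivial bundle with Green function $\varphi$ at the given place of $k_0$. Write it as $\ov E_1-\ov E_2$, with $\ov E_i$ nef on a compactification of $X_0$. By \eqref{eq:sizes}, the following holds on $Z_n$ for $0<t\le1$:
\[
(\ov L+t\ov E_1)^{e+1}-(e+1)\,t\,(\ov L+t\ov E_1)^e\cdot\ov E_2
=\ov L^{\,e+1}+(e+1)\,t\,\ov L^{\,e}\cdot\ov{\mathcal O}(\varphi)+O(t^2\Pi).
\]
The first term on the right is nonnegative. By \eqref{eq:degree}, the second is at least $ct\Pi$ for some $c>0$. Fix a small rational $t$. For every sufficiently small $\delta$, inequality \eqref{eq:yuan} shows that $\ov D=\ov L_\delta+t\,\ov{\mathcal O}(\varphi)$ has positive volume on $\ov Z_n$. Lemma~\ref{lem:transfer} gives
\[
t\lim h_{\ov{\mathcal O}(\varphi)}(x_{0,n})\ge-\delta\lim h_{\ov N}(x_n).
\]
Let $\delta\to0$. The height on the left is a fixed positive multiple of the average of $\varphi$.
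\end{proof}

\section{Unlikely intersections in abelian schemes}\label{sec:main}

\subsection{The rank inequality}\label{sub:rank}

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
We treat first the systems without a bounded level, and then those with one. In each class, suppose that there is a counterexample, and choose one with $m$ minimal.

\smallskip\noindent\emph{Step 1: quotients.}
For a product $G=\prod G_\ell$ of abelian subvarieties, put $\df(G):=\rk(\Psi|G)-f(G)$. We claim that
\begin{equation}\label{eq:def}
\df(G)\ge1\qquad\text{unless}\qquad f(G)=\rk(\Psi|G)=0 .
\end{equation}
This is clear if $f(G)=0$, so assume $f(G)>0$. Each $G_\ell$ is the product of abelian subvarieties of $\cB_\ell$ and $A_\ell$. The quotient pair is defined over a finite extension $K_\ell'$ of $\Qb(q_{G_\ell}(x_\ell))$. Since $Z_\ell'$ is a locus over a field containing $K_\ell^-$, we have
\[
f(G_\ell)\le\trdeg(K_\ell K_\ell'/K_\ell'K_\ell^-),\qquad\text{hence}\qquad
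\trdeg(K_\ell'K_\ell^-/K_\ell^-)\le m_\ell-f(G_\ell).
\]

Let $\Psi'$ be the orthogonal projector of $\cG/G$ whose kernel is the image of $\ker\Psi$. It has rank $\rk\Psi-\rk(\Psi|G)$. Its composite with the quotient map factors through $\Psi$, so (S1) and (S3) pass to the quotient. So does (S2). By minimality, the quotient system satisfies the theorem:
\[
\rk\Psi-\rk(\Psi|G)\le m-f(G).
\]
Thus $\df(G)\ge\rk\Psi-m\ge1$, proving \eqref{eq:def}. Proposition~\ref{prop:rank} provides $G$ with $\df(G)=-\nu(\Psi)$. Therefore $\nu(\Psi)=0$.

\smallskip\noindent\emph{Step 2: no bounded level.}
Proposition~\ref{prop:high} gives $m=0$. By (S2), all $\cG_\ell$ are then zero, so $\rk\Psi=0$. This contradiction settles the first class. From now on there is a bounded level.

\smallskip\noindent\emph{Step 3: copies.}
The requirements on the sequences $(x_{\ell,n},H_{\ell,n})$, including $K_\ell^-\subseteq\bK^-(H_\ell)$, amount to countably many limits, inequalities and avoidances of closed subsets. They all hold in the ordinary sense along some subsequence. Any sequence of indices tending to infinity in this subsequence defines a \emph{copy} of the system. A copy has the same varieties and the same $\Psi$, and its value of $m$ is no larger. It is therefore again a minimal counterexample.

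Fix an integer $r\ge\rk\Phi+2$. Choose $r$ copies successively, each with much larger indices than the previous one. We can arrange that all unbounded scales of each copy are $\ll$ those of the next, and that the $r$ points of the bounded levels form a generic sequence in $X_0^r$. Merging these bounded levels gives a system with endomorphism $\Psi^{\times r}$.

Let $\Psi^\Delta$ act on the non-constant factors as $\Psi^{\times r}$ does, and on $A^r$ by
\[
(w_1,\dots,w_r)\longmapsto(\Phi w_1-\Phi w_2,\ \dots,\ \Phi w_{r-1}-\Phi w_r,\ 0).
\]
It defines a second system on the same levels.

\smallskip\noindent\emph{Step 4: the case $m_0=0$.}
Here $\cB_0=0$, and $y_0\in A_0(\Qb)$ is a fixed generating point. Evaluation at $y_0$ is thus injective on $\Hom(A_0,A)\otimes\bR$. Let $\Phi_0$ and $\Phi_+$ be the restrictions of $\Phi$ to $A_0$ and to $\prod_{\ell\ne0}A_\ell$. Let $p$ be a projector whose kernel is the image of $\Phi_+$. By (S1), $p\Phi_0(y_0)=0$, so $p\Phi_0=0$. Hence $\rk\Phi_+=\rk\Phi$.

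Now delete the bounded level from the system with endomorphism $\Psi^\Delta$. The term $\Phi_0(y_0)$ cancels in the differences, so (S1) still holds. The resulting system has no bounded level, and its endomorphism has rank
\[
r\rk\Psi-\rk\Phi\ge r(m+1)-\rk\Phi>rm .
\]
This contradicts Step~2.

We may now assume $m_0\ge1$. Put $g:=\rk\Psi_0$. By (S3), $g\le m_0$.

\smallskip\noindent\emph{Step 5: the case $g<m_0$.}
We first show that $\nu(\Psi^\Delta)=0$. Apply Proposition~\ref{prop:rank} to $\Psi^\Delta$, counting the $r$ copies of $X_0$ as separate factors. We obtain a product $G^{(j)}$ of abelian subvarieties in each copy. Let $E_j$ be the image under $\Phi$ of $\Lie(G^{(j)}\cap A)$. The rank of $\Psi^\Delta$ on $\prod G^{(j)}$ is $\sum\rk(\Psi|G^{(j)})-\dim\bigcap E_j$. Hence
\[
\nu(\Psi^\Delta)+\sum_j\df(G^{(j)})=\dim\bigcap_jE_j\le\rk\Phi<r .
\]
By \eqref{eq:def}, each defect is nonnegative, so one of them is zero. For that index, $E_j=0$. Thus $\nu(\Psi^\Delta)=0$.

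We also have $\nu(\Psi^{\times r})=0$ by Step~1. Proposition~\ref{prop:equi} gives
\[
\mu(\Psi^\Delta)=\mu(\Psi^{\times r})\qquad\text{on }X_0^r(\bC).
\]
The right-hand side is a finite average of products of $r$ probability measures with real-analytic densities. Its density is therefore positive at $(x,\dots,x)$ for general $x$.

On the other hand, since $g<m_0$, there is a nonzero $w\in T_xX_0$ with $\Psi_0d\varsigma_0(w)=0$. Consider the vector with components $(w,\dots,w)$ on $X_0^r$ and $0$ on the other levels. It lies in the kernel of the form $\omega$ attached to $\Psi^\Delta$, at every point above $(x,\dots,x)$. So the density of $\mu(\Psi^\Delta)$ vanishes there. This is a contradiction.

\smallskip\noindent\emph{Step 6: the case $g=m_0$.}
We return to the original system. Let $\Psi^\circ$ be obtained from $\Psi$ by replacing $\Psi_0$ with $0$. Proposition~\ref{prop:rank} gives $G$ with $f(G)=\nu(\Psi^\circ)+\rk(\Psi^\circ|G)$. For $G^+:=G+\cB_0$, we have
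\[
f(G^+)\ge f(G)\ge\nu(\Psi^\circ),\qquad\df(G^+)\le g-\nu(\Psi^\circ).
\]
As $g\ge1$, \eqref{eq:def} forces $\nu(\Psi^\circ)\le g-1$.

At a general point of $Z$, the form $\omega_0+\omega'$ is thus positive, $\omega_0$ has rank $g$, and $\omega'$ has a kernel of dimension at most $g-1$. Simultaneous diagonalization shows that
\[
\int_Z\omega_0^j\wedge\omega'^{\,e-j}>0\qquad\text{for }j=g-1,\ g.
\]
Let $\mu_j$ be the limit of the averages over $\tau$ of the measures \eqref{eq:push}. By the mixed form of \eqref{eq:degree}, $\mu_{g-1}$ and $\mu_g$ are nonzero.

We may replace $\Psi_0$ by $\sqrt c\,\Psi_0$ for any $c>0$. By Proposition~\ref{prop:equi}, the measures $\sum_j\binom ejc^j\mu_j$ are proportional for all $c$. Hence $\mu_{g-1}$ is a constant multiple of $\mu_g$. By \eqref{eq:push}, $\mu_g$ is a constant multiple of $\omega_0^g$, and
\[
\mu_{g-1}=\omega_0^{g-1}\wedge i\sum_k\alpha_k\wedge\ov\alpha_k,
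\]
where the $\alpha_k$ are pullbacks of invariant $1$-forms on $A_0$. Proposition~\ref{prop:rigid} gives $\mu_{g-1}=0$. This last contradiction proves the theorem.
\end{proof}

\subsection{Points of bounded height}

The next result will supply condition (S3).

\begin{prop}\label{prop:count}
Let $\xi$ be a generating section of an abelian scheme $\cG/X$ over $\Qb$, and let $(x_n)$ be a generic sequence of bounded height. If each $\xi(x_n)$ lies in a flat subgroup of codimension at least $b$, then $b\le\dim X$.
\end{prop}

\begin{proof}
We use induction on $d=\dim X$, the case $d=0$ being clear. We may assume that $X$ is smooth and affine, and that $q_0\colon X\to\fA$ is finite \'etale onto its image. Let $k_0$ be a number field of definition of all the data. By Northcott's theorem, the degree $D_n$ of $x_n$ over $k_0$ tends to infinity.

\smallskip\noindent\emph{A small relation.}
The fibres $\cG_{x_n}$ have bounded Faltings height. By \cite{GR}, their torsion over $k_0(x_n)$ has order at most $D_n^{O(1)}$, and their non-torsion points over this field have height at least $D_n^{-O(1)}$. Apply a basis of $\End(\cG)$ to $\xi(x_n)$; the resulting points have bounded height. By \cite[Theorem~A]{Mas}, their lattice of relations is generated by vectors of size polynomial in these bounds. In other words,
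\[
\{\phi\in\End(\cG):\phi\,\xi(x_n)=0\}
\]
is generated by elements of norm at most $D_n^{O(1)}$. It contains an element of rank at least $b$. The maximal rank is attained by a combination of the generators with bounded coefficients. So the lattice contains some $\phi_n$ with $\rk\phi_n\ge b$ and $|\phi_n|\le D_n^{O(1)}$.

\smallskip\noindent\emph{Counting.}
Since the height is bounded, half of the conjugates of $x_n$ lie in a fixed compact subset of $X(\bC)$. A positive proportion lie in a fixed small closed ball $\Delta$, near which $\beta$ is analytic. At these conjugates, $\phi_n\beta$ is an integer vector of norm at most $D_n^{O(1)}$.

The sets $\{(\phi\beta(x),x):x\in\Delta\}$, with $\phi$ a real matrix, form a family definable in $\bR_{\rm an}$. By \cite[Corollary~7.2]{HP}, for each $\varepsilon>0$ there is a constant $c$ with the following property. Suppose that more than $cT^\varepsilon$ points $x\in\Delta$ have $\phi\beta(x)$ integral of norm at most $T$. Then one of them is the initial point of a nonconstant continuous arc, analytic in its interior, along which $\phi\beta$ is semi-algebraic. We apply this to $\phi_n$, with $\varepsilon$ small. After replacing $x_n$ by a conjugate, the arc starts at $x_n$.

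Complexify a piece of the arc and apply Lemma~\ref{lem:AS} with $c=1$. The Zariski closure $F_n$ of the arc contains $x_n$, has positive dimension, and satisfies
\begin{equation}\label{eq:Fn}
\dim F_n\ge\rk(\phi_n|G_{W_n}),
\end{equation}
where $W_n$ is the corresponding bi-algebraic closure. Enlarge $F_n$ to a weakly optimal subvariety without increasing its weak defect. Then $\dim G_{W_n}$ increases by no more than $\dim F_n$ does. So \eqref{eq:Fn} remains true.

\smallskip\noindent\emph{Passage to a quotient.}
By Theorem~\ref{thm:gao}$(iii)$, the $W_n$ come from a fixed triple $(\mathbf Q,\mathcal Y,\mathbf N)$. The mixed Shimura variety of $(\mathbf Q,\mathcal Y)$ is finite over $\fA$, and $(x_n)$ is generic. Hence $F_n$ lifts to a fixed component of its fibre product with $X$, and this component dominates $X$. Since $\xi$ is generating, $V\subseteq\mathbf Q$. The subspace $V\cap\mathbf N$ defines a fixed abelian subvariety $G$ of $\cG$, which restricts to $G_{W_n}$.

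As $\mathbf N$ is normal in $\mathbf Q$, it acts trivially on $V/(V\cap\mathbf N)$. So $\cG/G$ is isotrivial along $F_n$, and $q_G$ contracts $F_n$ by Theorem~\ref{thm:gao}$(i)$. Using genericity again, we get
\[
f(G)\ge\dim F_n\ge\max\{1,\rk(\phi_n|G)\}.
\]
The image of $\xi(x_n)$ in $\cG/G$ lies in a flat subgroup of codimension $\rk\phi_n-\rk(\phi_n|G)\ge b-f(G)$. The quotient pair is defined over a base of dimension $d-f(G)<d$. By induction, $b-f(G)\le d-f(G)$.
\end{proof}

\subsection{The non-density theorems}

We start with a construction common to Theorems~\ref{thm:A}, \ref{thm:B} and~\ref{thm:C}. Suppose that the set in question is dense, and choose a generic sequence $(s_n)$ in it. This embeds $K=\Qb(S)$ in $\bK$. Let $\ov K$ be the algebraic closure of $K$ in $\bK$.

In the decomposition \eqref{eq:decomp}, a multiple of $\xi(s_n)$ lies in an abelian subvariety
\[
J_n=J_{0,n}\times J_{1,n}\times\dots\times J_{t,n},\qquad J_{0,n}\subseteq A,\quad J_{i,n}\subseteq B_i^{r_i}.
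\]
The codimensions $b_i$ of the factors are independent of $n$, and $b:=\sum_{i\ge0}b_i>d$. We say that $i\ge1$ is of \emph{torsion type} if $J_{i,n}=0$. In Theorem~\ref{thm:B} every $i$ is of torsion type. In Theorem~\ref{thm:A} we discard the factors $B_i^{r_i}$ with $b_i=0$. Every remaining $i$ is then of torsion type or has $\sigma_i$ modular.

Elements of $\bK$ whose heights have strictly increasing unbounded scales are algebraically independent. So the heights of elements of $\ov K$ have only finitely many orders of growth, say $1=H_0\ll H_1\ll\dots\ll H_q$. Put $\ov K_\ell:=\ov K\cap\bK(H_\ell)$ and $\ov K_{-1}:=\Qb$. Then
\begin{equation}\label{eq:tower}
\ov K\cap\bK^-(H_\ell)=\ov K_{\ell-1},\qquad\sum_\ell\trdeg(\ov K_\ell/\ov K_{\ell-1})=d .
\end{equation}

For each $\ell$, take the largest quotient of $A$ in which $y$ becomes $\ov K_\ell$-rational. By Poincar\'e reducibility we may write $A=\prod A_\ell$, up to isogeny, so that this quotient is $\prod_{j\le\ell}A_j$. The component $y_\ell$ is then $\ov K_\ell$-rational. For $\ell\ge1$, no nonzero quotient of $(A_\ell,y_\ell)$ is defined over $\ov K_{\ell-1}$.

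Assign $B_i^{r_i}$ to the least level $\ell$ for which the moduli point of $B_i$ is $\ov K_\ell$-rational, and choose a model of $B_i$ over $\ov K_\ell$. Then $\sigma_i$ is $\ov K_\ell$-rational too. For modular $\sigma_i$ this holds by definition. For torsion type, and under the hypothesis of Theorem~\ref{thm:C}, we have $\hat h(\sigma_i(s_n))=O(H_\ell)$, and we apply convention~$(5)$.

Let $(\cB_\ell,\varsigma_\ell)$ be the product of the pairs assigned to level $\ell$. Let $K_\ell\subseteq\ov K_\ell$ be a finitely generated field of definition of the data at that level. By \eqref{eq:tower}, condition (S2) holds and $m\le d$.

Consider the orthogonal projector with kernel $\operatorname{diag}(H_{\ell,n}^{-1/2})\Lie J_n$. It is a real endomorphism of rank $b$, and it annihilates the vector $(H_{\ell,n}^{-1/2}\xi_\ell(s_n))_\ell$. These vectors have bounded norm. The projectors converge to a projector $\Psi$ of rank $b$, which satisfies (S1) by convention~$(2)$. It preserves $A$ and each $B_i^{r_i}$, and has rank $b_i$ on the latter. So $\Psi$ has the form required in Definition~\ref{def:system}.

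\paragraph{Proof of Theorems~\ref{thm:A} and~\ref{thm:B}.}
It remains to check (S3). Proposition~\ref{prop:rank}, applied to $\cB_0/X_0$, gives an abelian subvariety $G=\prod G_i$ with $G_i\subseteq B_i^{r_i}$, such that the generic rank of $\Psi_0d\varsigma_0$ is
\[
\dim q_G(X_0)+\rk(\Psi_0|G).
\]

We form a new abelian scheme from the factors of $\cB_0$. For $i$ of torsion type, take $B_i^{r_i}/G_i$. For each other $i$ with $G_i\ne B_i^{r_i}$, take all of $B_i^{r_i}$. In the second case $B_i$ is a factor of $\cB_0/G$, and $\sigma_i$ is modular. So the new abelian scheme and its generating section are defined over a finite cover of $q_G(X_0)$.

Along our sequence, which has bounded height at this level, the section lies in flat subgroups. Their codimension is the sum of $\dim(B_i^{r_i}/G_i)$ over the first kind of index and of $b_i$ over the second. This is at least $\rk\Psi_0-\rk(\Psi_0|G)$. Proposition~\ref{prop:count} gives
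\[
\rk\Psi_0-\rk(\Psi_0|G)\le\dim q_G(X_0),
\]
which is (S3). We thus have a system, and Theorem~\ref{thm:rank} gives $b=\rk\Psi\le m\le d$. This contradicts $b>d$.\qed

\paragraph{Proof of Theorem~\ref{thm:C}.}
Here $A=A_0$, so $J_n$ is the product of its part on the bounded level and its part on the other levels. Let $b'$ and $b''$ be their codimensions. Proposition~\ref{prop:count} gives $b'\le m_0$. The unbounded levels form a system, so Theorem~\ref{thm:rank} gives $b''\le\sum_{\ell\ge1}m_\ell$. Again $b=b'+b''\le d$, a contradiction.\qed

\subsection{Double families}

\paragraph{Proof of Theorem~\ref{thm:D}.}
We use the notation of the introduction. Let $g_i$ be the relative dimension of $\cB_i/S_i$. Since $(f_1,f_2)$ is dominant, $\dim S_1\le g_2$. Hence $\dim\cA'\le g_1+g_2$. Over the open set $S=\{p\in\cA_1\cap\cA_2:t_2(p)\in\cA_1\}$, consider
\[
f_1^*\cB_1,\qquad(f_1\circ t_2)^*\cB_1,\qquad f_2^*\cB_2 .
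\]
We claim that these are pairwise non-isogenous over the geometric generic point.

Let $T$ be a very general complex fibre of $f_2$. The third scheme is constant on $T$. The first two are not isotrivial on $T$, because $f_1|_T$ is dominant. To separate the first two, we use a variant of the isogeny rigidity of \cite{DT}. Let $\kappa$ be the curvature form of the Hodge line bundle of $f_1^*\cB_1$ on $T\cap\cA_1$. It depends only on the geometric isogeny class. If the first two schemes were isogenous, $\kappa$ would be invariant under $t_2$. All orbits of $t_2$ on $T$ are Zariski dense, so the translates of $T\cap\cA_1$ cover $T$. Thus $\kappa$ would extend to $T$, as a form which is locally a pullback of the Siegel metric. By the Ahlfors--Schwarz lemma, it would vanish on every line $\bC\to T$. This contradicts non-isotriviality and proves the claim.

For $i=1,2$, choose a maximal tuple of sections of $\cB_i$ which are independent over the geometric endomorphism algebra. It is finite by the Lang--N\'eron theorem. Pulling back these tuples gives a section $\xi$ of a product of powers of the three schemes. By the claim, $\xi$ is generating. Its three components are modular, by maximal variation.

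At a point of $R_i$, the $i$-th tuple satisfies a nonzero linear relation. Such a relation defines a flat subgroup of codimension $g_i$. So at each point $p\in S$ as in the statement, $\xi(p)$ lies in a flat subgroup of codimension $2g_1+g_2>\dim S$. By Theorem~\ref{thm:A}, these points are not dense. Let $Y$ be the union of their closure with $\cA'\setminus S$.

Finally, suppose that $p\in S(\Qb)$ has finite orbit under $\langle t_\tau,t_2\rangle$. Then $\tau$ takes torsion values at $f_1(p)$ and $f_1(t_2(p))$, and the section defining $t_2$ takes a torsion value at $f_2(p)$. Hence $p\in Y$.\qed

\end{document}
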